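\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title[The mean action of invariant measures and periodic orbits]{The asymptotic mean action of invariant measures and of periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean actions of the periodic orbits of an exact $C^1$ diffeomorphism of a compact surface with boundary are dense in a segment. This answers a question of Hutchings. In genus zero, and for maps isotopic to the identity, the segment is exactly the set of mean actions of all invariant probability measures. This answers a question of Bechara Senior, Le Calvez and Pirnapasov, and extends their theorem on pseudo-rotations to all area-preserving disk maps. We also remove the boundary hypothesis from their theorem on asymptotic linking numbers.
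\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{The asymptotic mean action of an area-preserving map}

Let $\Sigma$ be a compact connected surface with nonempty boundary, and let $\lambda$ be a smooth one-form such that $\omega=d\lambda$ is an area form. A $C^1$ diffeomorphism $f$ of $\Sigma$ is \emph{exact}, or has \emph{zero flux}, if
\[
f^*\lambda-\lambda=da
\]
for some function $a$. We fix such a function and call it the \emph{action}. The \emph{asymptotic mean action} of a point is
\[
a^\infty(x)=\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}a(f^i(x)),
\]
when the limit exists. We compare the two sets
\[
\Sp(f)=\{a^\infty(x): x\in\mathrm{Per}(f)\},\qquad
\I(f)=\Big\{\int a\,d\mu:\ \mu \text{ an invariant probability measure}\Big\}.
\]
The first is the \emph{mean action spectrum}; all periodic orbits are counted, contractible or not. The second is a segment. It contains every value of $a^\infty$, and also the Calabi invariant $\mathrm{CAL}(f)=\int a\,\omega\big/\int\omega$. Throughout, a segment may be a single point.

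The main example is the unit disk $\D$ with $\omega=\frac r\pi\,dr\wedge d\theta$, where every area-preserving diffeomorphism is exact. An isotopy $\tilde f$ from the identity to $f$ has a boundary rotation number $\rho(\tilde f)$, and we normalize $a$ so that $a^\infty=\rho(\tilde f)$ on $\partial\D$.

Hutchings \cite{H1} proved that $\inf\Sp(f)\le\mathrm{CAL}(f)$ for smooth disk maps that are rotations near the boundary and satisfy $\mathrm{CAL}(f)<\rho(\tilde f)$. This inequality was extended in \cite{W,Pi,PP,H2}. An area-preserving disk map with exactly one periodic point is called an \emph{irrational pseudo-rotation}. For these maps Bechara Senior, Le Calvez and Pirnapasov, building on \cite{L1}, went beyond the Calabi invariant.

\begin{thm}[\cite{BLP}]\label{t:BLP}
Let $f$ be a $C^1$ irrational pseudo-rotation whose restriction to $\partial\D$ is $C^1$ conjugate to a rotation. Then the Birkhoff averages of $a$ converge uniformly to $\rho(\tilde f)$.
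\end{thm}

Two questions ask what happens for general maps.

\begin{ques}\label{q}
\leavevmode
\begin{enumerate}
\item (Hutchings \cite{H2}, see \cite[Question 1.1]{ACPS}.) Is $\overline{\Sp(f)}$ a segment for every surface map with zero flux?
\item (\cite[Question 1.2]{BLP}, after \cite{BHS}.) For an area-preserving disk map, does every value of $a^\infty$ lie in $\overline{\Sp(f)}$?
\end{enumerate}
\end{ques}

The second question was answered for autonomous disk maps in \cite{Be}, and the first is known for these maps and for monotone twist maps (see \cite{ACPS}). The strongest general result is due to Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin \cite{ACPS}. They show, with control of the periods, that $\overline{\Sp(f)}$ contains some segment of positive length when $f$ is a smooth disk map that is neither periodic nor a pseudo-rotation. We answer both questions affirmatively.

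\begin{thm}\label{t:segment}
Let $f$ be an exact $C^1$ diffeomorphism of $\Sigma$ with a periodic point. Then $\overline{\Sp(f)}$ is a segment. It contains $\mathrm{CAL}(f)$ and the values of $a^\infty$ on $\partial\Sigma$.
\end{thm}

\begin{thm}\label{t:all}
Suppose in addition that $\Sigma$ has genus zero, or that a power of $f$ is isotopic to the identity. Then
\[
\overline{\Sp(f)}=\I(f).
\]
\end{thm}

\begin{rem}
Nothing is assumed about genericity or about the behaviour at the boundary, and Theorem \ref{t:segment} holds in every isotopy class. A periodic point always exists unless $\Sigma$ is an annulus. For the isotopy classes not covered by Theorem \ref{t:all}, we prove $\int a\,d\mu\in\overline{\Sp(f)}$ only under a homological condition on $\mu$ (see Proposition \ref{p:hull}). We do not know whether that condition always holds. Our proofs give no bound on the periods.
\end{rem}

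\begin{cor}\label{c:disk}
For every area-preserving $C^1$ diffeomorphism of $\D$, the distance from $\frac1n\sum_{i<n}a(f^i(x))$ to the segment $\overline{\Sp(f)}$ tends to zero uniformly in $x$. In particular Question \ref{q}(2) has a positive answer, and Theorem \ref{t:BLP} holds for every $C^1$ irrational pseudo-rotation.
\end{cor}

\begin{proof}
A limit point of empirical measures of longer and longer orbit segments is invariant. So every limit point of the averages lies in $\I(f)=\overline{\Sp(f)}$. For a pseudo-rotation this set is one point, and it contains $\rho(\tilde f)$.
\end{proof}

\subsection{The asymptotic orbit linking number of an irrational pseudo-rotation}

For an isotopy $\tilde f=(f_t)$ of $\D$ and $x\ne y$, let $W_{\tilde f}(x,y)$ be the variation of the argument of $f_t(y)-f_t(x)$, divided by $2\pi$. Let $\mathbb O$ be the set of pairs of points with disjoint orbits. The next result was proved in \cite{BLP} under the boundary hypothesis of Theorem \ref{t:BLP}.

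\begin{thm}\label{t:link}
For every $C^1$ irrational pseudo-rotation,
\[
\frac1{n^2}\sum_{i,j=0}^{n-1}W_{\tilde f}(f^i(x),f^j(y))\longrightarrow\rho(\tilde f)
\qquad\text{uniformly on }\mathbb O.
\]
\end{thm}

\medskip
\noindent{\bf Structure of the article:}
An invariant measure can be added to the area without changing the dynamics. We apply the Weyl law of periodic Floer homology to a smoothing of this sum and vary the weights. Smoothing creates spurious periodic orbits, so the degree in the Weyl law must be fixed before the smoothing is removed. The main point is a smoothing whose removal changes the spectral invariants by an amount bounded independently of the map. This error disappears when we iterate.

Section 2 collects the tools. Section 3 constructs the smoothing and shows that, up to a bounded error, the mean action is a cohomology class on the complement of finitely many periodic orbits. Section 4 proves the theorems.

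Differentiating a Weyl law is an idea of Irie \cite{Ir}, which we use in the form given by Prasad \cite{Pr}. Hutchings \cite{H2} uses a Weyl law to obtain non-generic results of a related kind. For generic Reeb flows, action is compared with linking with periodic orbits in \cite{BHS,CDHR}. Nielsen--Thurston theory is combined with the Poincar\'e--Birkhoff theorem in \cite{L2}, and collar extensions like ours appear in \cite{Pi,ACPS}.

\section{Preliminaries}

\subsection{Extension to a closed surface}

Near each boundary circle there are coordinates $(\theta,y)\in\R/\Z\times(-y_0,0]$ in which $\lambda=(y+\ell)\,d\theta+dk$, for a constant $\ell$ and a function $k$. Continuing these coordinates to $y>0$, we attach collars to $\Sigma$. This gives a compact surface $\Sigma'$ and a slightly larger open surface $U$. Gluing in disks gives a closed surface $S$.

Extend $\lambda$ to $S$ with $d\lambda>0$ near $\overline U$. Choose a two-form $\kappa\ge0$, supported in $S\setminus\overline U$ and with integer integral on each of its components, such that $\omega=d\lambda+\kappa$ is an area form on $S$. Put $A=\int_S\omega=\int_S\kappa$. Finally, fix an immersion $U\to\R^2$, which gives flat coordinates on $U$. The letter $C$ denotes constants that depend only on these data.

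\begin{defn}
A \emph{model map} is a $C^1$ diffeomorphism $F$ of $S$, supported in the interior of $\Sigma'$, together with a function $a_F$ such that $F^*\lambda-\lambda=da_F$. We define $\Sp(F)$ using $a_F$.
\end{defn}

\begin{lem}\label{l:ext}
If $f$ is exact and preserves each boundary circle, it extends to a model map $F$ with $a_F=a$ on $\Sigma$, such that $a_F$ has oscillation at most $C$ on each component of $S\setminus\operatorname{int}\Sigma$. On each collar, $F$ has a lift $(\theta,y)\mapsto(\Theta,Y)$ that is the identity near $\partial\Sigma'$ and satisfies $|\Theta-\theta|\le3$.
\end{lem}

\begin{proof}
Near a boundary circle, lift $f$ to $(\theta,y)\mapsto(\Theta,Y)$ with boundary rotation number in $[0,1)$. Then $|\Theta-\theta|<2$ on the boundary. Since $\partial_yY>0$ there, $(\theta,Y)$ are $C^1$ coordinates nearby. The form $(y-Y)\,d\theta+(\Theta-\theta)\,dY$ is closed and restricts to zero on the boundary. So it equals $dG$ for a $C^2$ function $G(\theta,Y)$ with $G(\theta,0)=0$. On the boundary, $1+G_{\theta Y}=\partial_\theta\Theta>0$.

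Extend $G$ to a $C^2$ function for $Y>0$; then $G$ and $G_\theta$ are $O(Y)$. Let $\chi(Y)\in[0,1]$ equal $1$ near $\{Y\le0\}$, vanish for $Y\ge\eta$, and satisfy $|Y\chi'|\le\eta$. For small $\eta$, the function $\tilde G=\chi G$ satisfies $1+\tilde G_{\theta Y}>0$, $|\tilde G_Y|\le3$ and $|\tilde G|\le1$ on $\{Y\ge0\}$. Hence the equations
\[
y=Y+\tilde G_\theta,\qquad \Theta=\theta+\tilde G_Y
\]
define a $C^1$ extension $F$, equal to the identity for $y\ge\eta$. On the collar, $F^*\lambda-\lambda$ is the differential of
\[
(Y+\ell)(\Theta-\theta)-\tilde G+k\circ F-k,
\]
and this function is bounded by $C$.
\end{proof}

Applying the lemma to the powers of $f$, we see that $a^\infty$ exists and is constant on each boundary circle.

\subsection{Spectral invariants of closed two-forms}

Let $M$ be the mapping torus of a smooth orientation-preserving diffeomorphism of $S$, with projection $t:M\to\R/\Z$. We identify $H^2(M;\R)$ with $H_1(M;\R)$. A smooth closed two-form is \emph{positive} if it is positive on the fibers. Its kernel is then spanned by a unique vector field on which $dt=1$. An \emph{orbit set} of the form is a finite sum of closed orbits of this field, and its \emph{degree} is the integral of $dt$.

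\begin{thm}[\cite{CGPZ,Pr}; see also \cite{EH}]\label{t:pfh}
Let $\Omega$ be positive, with rational class and fiber area $B$. There are classes $\Gamma_k\in H_1(M;\Z)$ of degree $d_k\to\infty$, with $B\Gamma_k/d_k\to[\Omega]$, and functions $\sigma_k:C^\infty(M)\to\R$ with the following properties.
\begin{enumerate}
\item $(\sigma_k(H)-\sigma_k(0))/d_k\to B^{-1}\int_MH\,dt\wedge\Omega$ for every $H$.
\item For every smooth path $(H_s)_{s\in[0,1]}$, there are $s$ and an orbit set $\alpha$ of $\Omega+dH_s\wedge dt$ in the class $\Gamma_k$ such that $\sigma_k(H_1)-\sigma_k(H_0)\le\int_\alpha\partial_sH_s\,dt$.
\end{enumerate}
\end{thm}

Here the $\Gamma_k$ are monotone classes, and $\sigma_k$ is a spectral invariant of twisted periodic Floer homology plus the integral of $H\,dt$ over the reference cycle. Nonvanishing, Hofer continuity, spectrality and the Weyl law (1) are proved in \cite{CGPZ} and summarized in \cite[\S2.5]{Pr}. By \cite[Lemmas 3.2 and 3.3]{Pr}, along a generic path the Lipschitz function $\sigma_k(H_s)$ has, for almost every $s$, derivative $\int_\alpha\partial_sH_s\,dt$ for some $\alpha$ as in (2). Integration gives (2) for generic paths, and compactness of the orbit sets of a given degree gives it for all paths. In these references $H$ vanishes near one fiber; reparametrizing time removes this restriction.

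We need a version in which the area form of the fibers may vary.

\begin{prop}\label{p:weyl}
In the setting of Theorem \ref{t:pfh}, let $\mathcal B$ be the convex set of smooth one-forms $\beta$ such that $\Omega+d\beta$ is positive. There are functions $\hat\sigma_k:\mathcal B\to\R$ with $\hat\sigma_k(0)=0$ and the following properties.
\begin{enumerate}
\item $\hat\sigma_k(\beta)\to B^{-1}\int_M\beta\wedge(\Omega+\frac12d\beta)$ for every $\beta$.
\item For $\beta_0,\beta_1\in\mathcal B$, some convex combination of $\Omega+d\beta_0$ and $\Omega+d\beta_1$ has an orbit set $\alpha$ in the class $\Gamma_k$ such that
\[
\hat\sigma_k(\beta_1)-\hat\sigma_k(\beta_0)\le\frac1{d_k}\int_\alpha(\beta_1-\beta_0).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use Moser's argument in the fibers. For $\tau\in[0,1]$, let $Y_\tau$ be the vector field tangent to the fibers for which
\[
\beta+\iota_{Y_\tau}(\Omega+\tau\,d\beta)=h_\tau\,dt
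\]
for some function $h_\tau$. Let $\Psi_\tau$ be its flow, and put $H_\beta=\int_0^1h_\tau\circ\Psi_\tau\,d\tau$. By Cartan's formula, $\Psi_\tau^*(\Omega+\tau\,d\beta)$ agrees with $\Omega$ on the fibers, and $\Psi_1^*(\Omega+d\beta)=\Omega+dH_\beta\wedge dt$. Define $\hat\sigma_k(\beta)=(\sigma_k(H_\beta)-\sigma_k(0))/d_k$. In dimension three, $\iota_Y\Omega'\wedge\Omega'=0$ for every two-form $\Omega'$. Hence
\[
\int_MH_\beta\,dt\wedge\Omega=\int_0^1\!\!\int_M\beta\wedge(\Omega+\tau\,d\beta)\,d\tau,
\]
which gives (1).

For any closed curve $\alpha'$, put $\alpha=\Psi_1(\alpha')$, and let $\Xi$ be the cylinder swept out by the curves $\Psi_\tau(\alpha')$. Then
\[
\int_{\alpha'}H_\beta\,dt=\int_\alpha\beta+\int_\Xi\Omega.
\]
Differentiate this along $\beta_s=(1-s)\beta_0+s\beta_1$, keeping $\alpha'$ fixed. The motion of $\alpha$ contributes the integral over $\alpha$ of a contraction of $\Omega+d\beta_s$, which vanishes if $\alpha$ is an orbit of this form. In that case $\int_{\alpha'}\partial_sH_{\beta_s}\,dt=\int_\alpha(\beta_1-\beta_0)$. So (2) follows from Theorem \ref{t:pfh}(2).
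\end{proof}

\subsection{Mean values of a cohomology class}

Let $\varphi$ be an orientation-preserving homeomorphism of a compact connected surface $R$, and let $u$ be a real cohomology class of degree one on its mapping torus. For a periodic point $z$, let $u(z)$ be the value of $u$ on the closed orbit of $z$, divided by the period. For a boundary circle $c$, let $u(c)=\lim u(\gamma_n)/n$, where $\gamma_n$ is an orbit segment of length $n$ starting on $c$, closed up by a path of bounded length. The limit exists because circle homeomorphisms have rotation numbers.

\begin{prop}\label{p:top}
Suppose that $\chi(R)<0$, and that on the interior of $R$ the map $\varphi$ is a $C^1$ diffeomorphism, exact with respect to a primitive of an area form. If $c,c'$ are boundary circles with $u(c)<u(c')$, then every point of $[u(c),u(c')]$ is a limit of values $u(z)$ of interior periodic points.
\end{prop}

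\begin{proof}
Passing to a power multiplies all values by the exponent. So we may assume that $\varphi$ is isotopic to a Nielsen--Thurston representative $\varphi_0$ of the following form \cite{CB,JG}. There are finitely many disjoint essential annuli, including a collar of each boundary circle. The complementary \emph{pieces} have negative Euler characteristic. Each annulus, each piece and each of their boundary circles is invariant. On each piece, $\varphi_0$ is either the identity or a pseudo-Anosov map that fixes the prongs at the boundary.

The lifts of the powers of $\varphi$ to the universal cover of $R$ form the deck group of the mapping torus. We view $u$ as a homomorphism on this group, with the sign chosen so that $u(h)=n\,u(z)$ when $h$ lifts $\varphi^n$ and fixes a point above $z$. The isotopy identifies these lifts with the lifts of the powers of $\varphi_0$. All lifts extend to the closed disk $\overline R$ obtained by adding the ideal points, and corresponding lifts agree on the ideal points. We now attach a segment to each piece and to each annulus.

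\emph{Pieces.} For a piece $X$, let $J_X$ be the closure of the set of values of the periodic points of $\varphi_0$ in $X$. If $\varphi_0|_X$ is the identity, $J_X$ is a point. Otherwise a Markov partition codes $\varphi_0|_X$ by a transitive subshift of finite type, and $u$ is computed by adding weights along loops \cite{Fri}. Concatenating loops shows that $J_X$ is a segment, in which the values of regular interior periodic points are dense. Each such point forms an essential Nielsen class \cite{JG}, so its value is also the value of a periodic point of $\varphi$.

\emph{Annuli.} Let $T$ be a deck transformation of the universal cover of $R$ that corresponds to the core of an annulus. Let $h$ be a lift of $\varphi$ commuting with $T$. Removing the two fixed points of $T$ from $\overline R$ leaves a strip, whose quotient by $T$ is a closed annulus. Let $\tau_\pm$ be the translation numbers of $h$ on the two sides of the strip, in units of $T$. Let $J_T$ be the segment with endpoints $u(h)-\tau_\pm u(T)$. These endpoints do not depend on the choice of $h$.

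If a side of the strip is a lift of a boundary circle $c''$, the corresponding endpoint is $u(c'')$. Otherwise a piece $X$ is adjacent to the annulus on that side. Choose $h$ so that the corresponding lift of $\varphi_0$ fixes a point on the adjacent boundary line of the lifted piece. Then $h$ fixes an ideal point on that side: a limit point of the lifted piece in the identity case, and the end of a prong in the pseudo-Anosov case. So the translation number is zero, and the endpoint $u(h)$ belongs to $J_X$.

Let $k/n$ lie strictly between $\tau_-$ and $\tau_+$, with $n>0$. Then $T^{-k}h^n$ moves the two sides of the strip in opposite directions. Suppose it has no fixed point. For large $l$, the map it induces on the quotient by $T^l$ has no fixed point either. By the topological Poincar\'e--Birkhoff theorem \cite{Ca,Gu}, some essential simple closed curve in the interior of this annulus is disjoint from its image. We may take the curve smooth. By exactness and Stokes' theorem, the region between the two curves has area zero, which is absurd. Hence $u(h)-\frac kn u(T)$ is the value of an interior periodic point of $\varphi$.

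Since $R$ is connected, the union of the finitely many segments $J_X$ and $J_T$ is connected, and it contains $u(c)$ and $u(c')$. Values of periodic points of $\varphi$ are dense in each of these segments that has positive length. Periodic points on $\partial R$ account for only finitely many values. The proposition follows.
\end{proof}

\section{Smoothings of invariant measures and their properties}

Throughout this section $F$ is a fixed model map.

\subsection{Steps}

Choose $\delta>0$ such that every point of $\Sigma'$ is the center of a Euclidean disk of radius $10\delta$ in $U$.

\begin{defn}
A \emph{step} is a $C^1$ path $\gamma:[0,1]\to S$ whose velocity is zero outside $U$, and which in $U$ has speed at most $\delta$, horizontal velocity for $t\le\frac12$ and vertical velocity for $t\ge\frac12$.
\end{defn}

At each time and point, the allowed velocities form a convex set. Fix smooth functions $\chi_1,\chi_2:[0,1]\to[0,1]$ that increase from $0$ to $1$, with derivatives at most $3$ and supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. Two points $p,q$ within $\delta/3$ of each other in one of our disks are joined by the step
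\[
\gamma_{p,q}(t)=\big(p_1+\chi_1(t)(q_1-p_1),\ p_2+\chi_2(t)(q_2-p_2)\big).
\]
For any $p\in S$, we let $\gamma_{p,p}$ be the constant path.

There are smooth model maps $g_j$ with $g_j\to F$ and $a_{g_j}\to a_F$ in $C^1$. Indeed, Zehnder's smoothing \cite{Z} is local, so it gives smooth area-preserving approximations $g$ supported in the interior of $\Sigma'$. The class of $g^*\lambda-\lambda$ in $H^1(\Sigma';\R)$ is small and vanishes on the boundary. It is removed by composing $g$ with a small symplectic flow supported in the interior.

Discarding initial terms, we may assume that the $g_j$ are as $C^1$-close to $F$ as we wish. Put $\psi=g_1$, with $d(\psi x,Fx)<\delta/10$ for all $x$, and let
\[
M=[0,1]\times S\,/\,(1,x)\sim(0,\psi x).
\]
We identify steps with their graphs in $M$. For $g=F$ or $g=g_j$, the map $x\mapsto\gamma_{\psi x,gx}(t)$ is $\psi$ followed by a map $C^1$-close to the identity. Hence $(t,x)\mapsto(t,\gamma_{\psi x,gx}(t))$ is a diffeomorphism from the mapping torus of $g$ to $M$. Let $\Omega_g$ and $\Lambda_g$ be the images under this diffeomorphism of $\omega$ and of $\lambda+d(\chi_1(t)a_g)$. The form $\kappa$ also defines a closed form on $M$, and
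\[
\Omega_g=\kappa+d\Lambda_g.
\]
For $g=g_j$ these forms are smooth. They converge uniformly to the continuous forms $\Omega_F$ and $\Lambda_F$, so Stokes' theorem applies to the latter as well.

Write $\gamma_x=\gamma_{\psi x,Fx}$. These steps are the trajectories of a $C^1$ vector field $X_F$ on $M$, whose closed orbits correspond to the periodic orbits of $F$. For a one-form $\zeta$ and a finite invariant measure $\mu$, of mass $\|\mu\|$, put
\[
\langle\zeta,\mu\rangle=\int\Big(\int_{\gamma_x}\zeta\Big)d\mu(x).
\]
Then $\langle\Lambda_F,\mu\rangle=\int a_F\,d\mu$ and $\int_M\zeta\wedge\Omega_F=\langle\zeta,\omega\rangle$. Restricting to closed forms $\zeta$ defines the asymptotic cycle $[\mu]\in H_1(M;\R)$.

A \emph{periodic measure} is the uniform probability measure on a periodic orbit. Let $V\subset H_1(M;\R)$ be the span of the classes of periodic measures. It is a rational subspace, and it is spanned by orbits in $\Sigma'$, because $F$ is the identity on the remaining disks. Consequently:
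\begin{equation}\label{e:rat}
\parbox{0.85\textwidth}{if $[\mu]\in V$, then adding to $\mu$ an arbitrarily small positive combination of periodic measures in $\Sigma'$ makes its class rational.}
\end{equation}
The class $[\omega]=[\kappa]$ is rational and lies in $V$. It is represented by the cycle $K=\sum w_i\gamma_{x_i}$, where we take one point $x_i$ in each component of $S\setminus\overline U$ and $w_i$ is the integral of $\kappa$ over that component.

\subsection{The smoothing}

A \emph{balanced measure} is a finite measure $m$ on
\[
\{(x,x')\in\Sigma'\times\Sigma':d(\psi x,x')\le\delta/10\}
\]
whose two marginals are equal. An invariant measure on $\Sigma'$ gives one by $x\mapsto(x,Fx)$, and so does a periodic pseudo-orbit with small jumps.

Fix a smooth probability density supported in the unit disk, and let $v,v'$ be independent random vectors with this density. Choose $r_0>0$ so small that, for $r\le r_0$, the points $\psi(x+rv)$ and $x'+rv'$ are within $\delta/3$ of each other, and each arc $\psi(x+[0,r_0]v)$ with $v\neq0$ is a graph over a line. For $0<r\le r_0$ put
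\[
\gamma^r=\gamma_{\psi(x+rv),\,x'+rv'},
\]
and define $\Omega^r_m$ by
\[
\int_M\zeta\wedge\Omega_m^r=\int\mathbb E\Big(\int_{\gamma^r}\zeta\Big)\,dm(x,x')\qquad\text{for all one-forms }\zeta.
\]

For each $t$, the map $(v,v')\mapsto\gamma^r(t)$ is a submersion. So $\Omega^r_m$ is obtained by integration along fibers, and is a smooth closed form on $[0,1]\times S$. Near $t=0$ and $t=1$ it does not depend on $t$, and the two ends match because $m$ is balanced. Thus $\Omega_m^r$ is a smooth closed form on $M$. It is nonnegative on the fibers, with fiber area $\|m\|$. For fixed $r$ it depends linearly and continuously on $m$, for the weak$^*$ topology. For an invariant measure $\mu$ its class is $[\mu]$. We abbreviate $\Omega_m=\Omega_m^{r_0}$.

Consider a positive form that is a nonnegative combination of forms $\Omega^r_m$, $\Omega_{g_j}$ and $\kappa$. At each point, its vector field is an average of the velocities of the steps through that point which define these forms. By convexity, \emph{its orbits are made of steps}. This is what makes the next bound useful.

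\begin{lem}\label{l:ribbon}
There is a smooth one-form $\beta^r_m$ with $d\beta_m^r=\Omega_m-\Omega_m^r$ such that
\[
\Big|\int_\gamma\beta_m^r\Big|\le3\|m\|\qquad\text{for every step }\gamma.
\]
\end{lem}

\begin{proof}
Consider the ribbons $(t,\tau)\mapsto(t,\gamma^\tau(t))$, defined on $[0,1]\times[r,r_0]$. Define $\beta^r_m$ by requiring $\int_M\beta_m^r\wedge\Omega'$ to be the integral of $\Omega'$ over the ribbon, averaged over $v,v'$ and integrated against $m$, for every two-form $\Omega'$. As above, it is a smooth form on $M$. The sides $t=0$ and $t=1$ of the ribbons cancel on average, since $m$ is balanced. With the appropriate orientation, Stokes' theorem gives $d\beta_m^r=\Omega_m-\Omega^r_m$.

The integral $\int_\gamma\beta^r_m$ is the corresponding average of the algebraic intersection numbers of $\gamma$ with the ribbons. For almost all $v,v'$, the step $\gamma$ misses the boundary of the ribbon. If it meets the ribbon, both lie in the Euclidean disk around $x'$. Up to sign, the intersection number is then the winding number around $0$ of
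\[
(t,\tau)\longmapsto\gamma^\tau(t)-\gamma(t)
\]
along the boundary of the rectangle.

On a side $\tau=\text{const}$, this vector moves first on a horizontal line and then on a vertical line. So its argument changes by less than $2\pi$. On a side $t=\text{const}$, it describes a graph over a line, which misses some ray from the origin. Again its argument changes by less than $2\pi$. The winding number is therefore at most $3$ in absolute value.
\end{proof}

The form $\beta^r_m$ vanishes on the support of $\kappa$. So for an invariant measure $\mu$ on $\Sigma'$ we have $\int\Lambda_F\wedge(\Omega_\mu-\Omega^r_\mu)=\langle\beta_\mu^r,\omega\rangle$. Letting $r\to0$ gives
\begin{equation}\label{e:action}
\Big|\int_M\Lambda_F\wedge\Omega_\mu-\int a_F\,d\mu\Big|\le3A\|\mu\|.
\end{equation}

\subsection{The main inequality}

\begin{prop}\label{p:main}
Let $\mu_0,\mu_1$ be finite invariant measures on $\Sigma'$ with the same rational class, and let $\xi$ be a smooth one-form with $d\xi=\Omega_{\mu_1}-\Omega_{\mu_0}$. For $t_0,t_1\in(0,1]$ put
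\[
\Omega_i=\Omega_{\mu_i}+t_i\Omega_F+(1-t_i)\kappa,\qquad
\zeta=\xi+(t_1-t_0)\Lambda_F,\qquad B=A+\|\mu_0\|.
\]
For every $\eps>0$ there is a convex combination $\nu$ of periodic measures of $F$ such that $B[\nu]$ is within $\eps$ of $[\mu_0]+[\kappa]$ and
\[
\langle\zeta,\nu\rangle\ge\frac1{2B}\int_M\zeta\wedge(\Omega_0+\Omega_1)-12\|\mu_0\|-\eps.
\]
\end{prop}

\begin{proof}
Fix a small $\eta>0$. Choose $g$ among the $g_j$ so that, for $g$ and all later terms, the forms $\Lambda_{g_j}$ and $\Omega_{g_j}$ are uniformly within $\eta$ of $\Lambda_F$ and $\Omega_F$. Define $\Omega_i^g$ and $\zeta^g$ by replacing $F$ with $g$. The forms $\Omega_i^g$ are positive, with rational class, and $\Omega_1^g=\Omega_0^g+d\zeta^g$.

Apply Proposition \ref{p:weyl} to $\Omega=\Omega^g_0$. Fix $k$ so large that $B\Gamma_k/d_k$ is within $\eps$ of $[\mu_0]+[\kappa]$ and
\begin{equation}\label{e:coarse}
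\hat\sigma_k(\zeta^g)\ge\frac1{2B}\int_M\zeta^g\wedge(\Omega^g_0+\Omega^g_1)-\eta.
\end{equation}

Only now do we remove the smoothing. Take $r_j\to0$, and for large $j$ put
\[
e_i^j=t_i(\Lambda_{g_j}-\Lambda_g)-\beta^{r_j}_{\mu_i},\qquad
\Omega_i^j=\Omega^g_i+de^j_i=\Omega_{\mu_i}^{r_j}+t_i\Omega_{g_j}+(1-t_i)\kappa.
\]
We have $\|\mu_1\|=\|\mu_0\|$. By Lemma \ref{l:ribbon}, the integral of $e_i^j$ over any step is at most $E=3\|\mu_0\|+O(\eta)$ in absolute value. The orbits of all convex combinations of $\Omega^g_i$ and $\Omega^j_i$ are made of steps. So Proposition \ref{p:weyl}(2), applied in both directions, gives
\[
|\hat\sigma_k(e_0^j)|\le E,\qquad|\hat\sigma_k(\zeta^g+e_1^j)-\hat\sigma_k(\zeta^g)|\le E.
\]
Apply it once more, to $e^j_0$ and $\zeta^g+e_1^j$. We obtain an orbit set $\alpha_j$ of a convex combination of $\Omega^j_0$ and $\Omega_1^j$, in the class $\Gamma_k$, with
\begin{equation}\label{e:fine}
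\frac1{d_k}\int_{\alpha_j}\zeta^g\ge\hat\sigma_k(\zeta^g)-4E.
\end{equation}

As $j\to\infty$, each step that enters the definition of $\Omega_0^j$ or $\Omega^j_1$ becomes uniformly $C^1$-close to some $\gamma_x$. Hence the vector fields of the convex combinations converge uniformly to $X_F$. The degree $d_k$ is fixed, so a subsequence of $\alpha_j$ converges in $C^1$ to an orbit set of $X_F$. Let $\nu$ be the corresponding probability measure, so that $[\nu]=\Gamma_k/d_k$. By \eqref{e:coarse} and \eqref{e:fine}, it satisfies the required inequality if $\eta$ is small enough.
\end{proof}

\subsection{Two consequences}

\begin{prop}\label{p:hull}
Let $\mu$ be an invariant probability measure on $\Sigma'$ with $[\mu]\in V$, and let $N\ge1$. Then $\int a_F\,d\mu$ is within $C(N+\|a_F\|_\infty/N)$ of the convex hull of $\Sp(F)$.
\end{prop}

\begin{proof}
By \eqref{e:rat}, we can add a measure of mass at most $1$ to $N\mu$ and obtain an invariant measure $\mu_0$ with rational class. Apply Proposition \ref{p:main} with $\mu_1=\mu_0$, $\xi=0$ and $\{t_0,t_1\}=\{\frac12,1\}$, in both orders. This gives convex combinations $\nu_\pm$ of periodic measures with
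\[
\pm\int a_F\,d\nu_\pm\ge\pm\frac1B\int_M\Lambda_F\wedge\Big(\Omega_{\mu_0}+\frac34\Omega_F+\frac14\kappa\Big)-24(N+1)-1.
\]
The forms $\Omega_F$ and $\kappa$ contribute at most $A\|a_F\|_\infty$ to the integral. We conclude with \eqref{e:action} and $N\le B\le N+1+A$.
\end{proof}

\begin{prop}\label{p:gap}
Every point of the convex hull of $\Sp(F)$ is within $C$ of $\Sp(F)$.
\end{prop}

\begin{proof}
\emph{Step 1: approximation of the action by a two-chain.}
Let $\mathcal T$ be the compact convex set of invariant probability measures on $\Sigma'$ with class in $V$. Consider the smooth real two-chains $Z$ in $M$ with $\partial Z=P-K$, where $P=\sum c_i\alpha_i$ is a finite real combination of closed orbits of $X_F$ with $\sum|c_i|\deg\alpha_i\le A+1$. These chains form a convex set, which contains $0$. Each defines a continuous affine function on $\mathcal T$,
\[
\Phi_Z(\mu)=\int_Z\Omega_\mu-\int_M\Lambda_F\wedge\Omega_\mu.
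\]
We claim that $\|\Phi_Z\|_\infty<12A+1$ for some $Z$.

Suppose not. By the Hahn--Banach theorem, there is a signed measure of norm one on $\mathcal T$ against which every $\Phi_Z$ has integral at least $12A+1$. Let $\mu_0$ and $\mu_1$ be the barycenters of its positive and negative parts. They are invariant measures with classes in $V$, and $\|\mu_0\|+\|\mu_1\|=1$. Extending $\Phi_Z$ linearly,
\[
\Phi_Z(\mu_1)-\Phi_Z(\mu_0)\le-12A-1\qquad\text{for all }Z.
\]
We may add any two-cycle to $Z$, so $\Omega_{\mu_1}-\Omega_{\mu_0}=d\xi$ for some smooth $\xi$. The form $\xi$ is closed on the solid tori that carry $\kappa$, so $\int_M\xi\wedge\kappa=\int_K\xi$. By Stokes' theorem, the last inequality becomes
\begin{equation}\label{e:HB}
\int_P\xi\le\int_M\xi\wedge\Omega_F-12A-1
\end{equation}
for all $P$ as above that are homologous to $K$.

By \eqref{e:rat}, after adding the same measure to $\mu_0$ and $\mu_1$, we may assume that their common class is rational and their mass is at most $1$. This does not change $\xi$. For small rational $s>0$, apply Proposition \ref{p:main} to $s\mu_0$, $s\mu_1$ and $s\xi$, with $t_0=t_1=1$ and $\eps=s^2$. Dividing by $s$, we find $\nu$ with
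\[
A\langle\xi,\nu\rangle\ge\int_M\xi\wedge\Omega_F-12A-O(s),\qquad A[\nu]-[K]=O(s).
\]
The last class lies in $V$. So we can cancel it by adding to $A\nu$ multiples, of size $O(s)$, of a fixed finite set of closed orbits spanning $V$. For small $s$ the resulting cycle $P$ contradicts \eqref{e:HB}. This proves the claim, and we fix such a chain $Z$.

\emph{Step 2: the cohomology class.}
Let $p,q$ be periodic points with $a_F^\infty(p)<a_F^\infty(q)$. We may take them in the interior of $\Sigma'$, since $a_F$ is locally constant off the support of $F$. Let $Q$ be the finite invariant set formed by the orbits of $p$ and $q$ and by the orbits in the interior of $\Sigma'$ that occur in $\partial Z$. Blow up $\Sigma'$ at $Q$. This gives a compact surface $R$ with $\chi(R)<0$, and $F$ induces a homeomorphism $\varphi$ of $R$, because it is $C^1$. Intersection with $Z$ defines a class $u$ on the mapping torus of the interior of $R$, and hence on that of $\varphi$.

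Let $m$ be the balanced probability measure of a periodic pseudo-orbit $(x_i)$ in the interior of $\Sigma'$. Suppose that the closed curve $\gamma$ formed by the steps $\gamma_{\psi x_i,x_{i+1}}$ misses $\partial Z$ and the closed orbits of $Q$. For small $r$ we have $\int_Z\Omega_m^r=u(\gamma)/\deg\gamma$. Since $\partial Z$ is made of steps, Lemma \ref{l:ribbon} gives
\begin{equation}\label{e:u}
\Big|\frac{u(\gamma)}{\deg\gamma}-\int_Z\Omega_m\Big|=\Big|\int_{\partial Z}\beta_m^r\Big|\le3(2A+1).
\end{equation}
Together with Step 1 and \eqref{e:action}, this shows that
\begin{equation}\label{e:close}
|u(z)-a_F^\infty(z)|\le C_1:=21A+4
\end{equation}
for every periodic point $z$ in the interior of $R$.

The same bound holds for the boundary circle $c_p$ above $p$:
\begin{equation}\label{e:closeb}
|u(c_p)-a_F^\infty(p)|\le C_1.
\end{equation}
To see this, let $n$ be a large multiple of the period of $p$. Take $x\neq p$ so close to $p$ that its first $n$ iterates stay very near the orbit of $p$, and consider the periodic pseudo-orbit $x,Fx,\dots,F^{n-1}x$. For generic $x$ its last step misses the closed orbit of $p$. Like every step, it turns less than once around that orbit. Hence $u(\gamma)/n\to u(c_p)$ as $n\to\infty$. Meanwhile $m$ tends to the periodic measure of $p$, and $\Omega_m$ is continuous in $m$. So \eqref{e:closeb} follows from \eqref{e:u}, Step 1 and \eqref{e:action}. The same argument applies to $q$.

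\emph{Step 3: conclusion.}
Take a number in $[a_F^\infty(p),a_F^\infty(q)]$ at distance more than $C_1$ from both endpoints. By \eqref{e:closeb} it lies strictly between $u(c_p)$ and $u(c_q)$. By Proposition \ref{p:top} it is a limit of values $u(z)$ of interior periodic points. By \eqref{e:close} it is within $C_1+1$ of $\Sp(F)$.
\end{proof}

\section{Proof of Main Results}

We give $f^n$ the action $\sum_{i<n}a\circ f^i$. Then $\Sp(f^n)=n\,\Sp(f)$, and the mean action of each $f$-invariant measure is multiplied by $n$. So we may replace $f$ by a power, and assume that it preserves each boundary circle. Let $F_n$ be the model map that Lemma \ref{l:ext} associates with $f^n$. The constants in Section 3 do not depend on the model map, so they do not depend on $n$.

\begin{proof}[Proof of Theorem \ref{t:segment}]
Let $\mathcal D$ be the finite set of values of $a^\infty$ on $\partial\Sigma$, and let $J$ be the closed convex hull of $\Sp(f)\cup\mathcal D$. By Lemma \ref{l:ext}, the sets $\Sp(F_n)$ and $n(\Sp(f)\cup\mathcal D)$ are at Hausdorff distance at most $C$. Proposition \ref{p:gap} then shows that every point of $J$ is within $C/n$ of $\Sp(f)\cup\mathcal D$. As $n$ is arbitrary, this set is dense in $J$.

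If $J$ has positive length, removing the finite set $\mathcal D$ does not affect density. If $J$ is a point, it equals $\Sp(f)$, which is nonempty. In both cases $\overline{\Sp(f)}=J$.

Now let $\mu$ be an invariant probability measure of $f$. Suppose that, for every $n$, its class lies in the space $V$ associated with $F_n$. We have $\|a_{F_n}\|_\infty\le n\|a\|_\infty+C$. Proposition \ref{p:hull} with $N=\sqrt n$ shows that $n\int a\,d\mu$ is within $O(\sqrt n)$ of $nJ$. Hence
\begin{equation}\label{e:in}
\int a\,d\mu\in J.
\end{equation}

This applies to the normalized area of $\Sigma$. Indeed, the area of $S$ has class $[\kappa]\in V$. The area outside $\Sigma$ is carried by invariant disks that contain fixed points, so its class is also in $V$. Thus $\mathrm{CAL}(f)\in J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Clearly $\overline{\Sp(f)}\subset\I(f)$. By \eqref{e:in}, it suffices to show that $V$ contains the class of every invariant measure of $F_n$. In genus zero, $S$ is a sphere and $H_1(M;\R)=\R=V$.

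In the other case we may assume that $f$ is isotopic to the identity and that the genus is positive. The map $f$ lifts to any finite cover of $\Sigma$, and the lift has the same sets $\Sp$ and $\I$. So we may assume that the genus is at least two. Then $F_n$ is isotopic to the identity of $S$, and its fixed points outside $\Sigma$ are contractible. Since $[\omega]=[\kappa]$, the rotation vector of the area is zero.

Guih\'eneuf, Le Calvez and Passeggi \cite{GLP} proved the following for a homeomorphism isotopic to the identity of a closed surface of genus at least two. If it preserves a probability measure of full support whose rotation vector is a multiple of an integer class, then the rotation vector of each ergodic measure is a limit of rotation vectors of periodic orbits. Hence $V$ contains the classes of all ergodic measures of $F_n$, and therefore those of all invariant measures.
\end{proof}

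\begin{proof}[Proof of Theorem \ref{t:link}]
Take for $\Sigma'$ and $U$ round disks in the plane, concentric with $\D$, with polar coordinates on the collar. Write $\rho=\rho(\tilde f)$ and $F=F_n$. Let $W_F$ be the winding function of an isotopy from the identity to $F$ supported in $\Sigma'$. Below, the implied constants do not depend on $n$.

If $x\notin\D$ and $y\in\D$, the angle between $x-y$ and $x$ is less than $\pi/2$. So Lemma \ref{l:ext} gives $W_F(x,y)=O(1)$. On $\D\times\D$ we have $W_F=W_{\tilde f^n}-m_n$ for an integer $m_n$. Let $p$ be the fixed point of $f$. By Franks' theorem \cite{Fra} (see \cite[\S1.1]{L1}), $W_{\tilde f^n}(p,y)=n\rho+o(n)$ uniformly in $y$. Taking $y\in\partial\D$, we get $m_n=n\rho+o(n)$.

Since $F$ is $C^1$, the function $W_F$ extends continuously to the blow-up of the diagonal, and its oscillation on each circle of directions is less than $\frac12$. A partition of unity therefore gives a continuous function $\overline W$ on $\overline U\times\overline U$ with $|\overline W-W_F|\le1$.

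Let $\mu,\mu'$ be $f$-invariant probability measures on $\D$. Put $w(x)=\int\overline W(x,y)\,d\mu'(y)$ on $U$, and $w=0$ elsewhere. Then $\|w\|_\infty=O(n)$. Every periodic point of $F$ is either $p$ or outside $\D$, so $w=o(n)$ uniformly on $\mathrm{Per}(F)$. We claim that
\begin{equation}\label{e:link}
\int w\,d\mu=o(n).
\end{equation}

Fix $b\in\partial\Sigma'$, with Dirac measure $\delta_b$. Let $\xi$ be a primitive of $\Omega_{\mu'}-\Omega_{\delta_b}$ with $\int_K\xi=0$. Trivialize $M$ by an isotopy from the identity to $\psi$ supported in $\Sigma'$. Then the integral of $\xi$ over a closed curve, or over a closed average of steps, is its average winding number with the steps defining $\Omega_{\mu'}$, minus the same quantity for $\Omega_{\delta_b}$.

Two steps turn less than once around each other. So two steps starting at $\psi x$ and $\psi y$, preceded by the isotopy, have winding number $W_\psi(x,y)+O(1)$. This equals $\overline W(x,y)+O(1)$ if $\psi$ is close enough to $F$. Moreover $\overline W(\cdot,b)=O(1)$. If $r_0$ is small enough, uniform continuity of $\overline W$ now gives
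\[
\langle\xi,\nu\rangle=\int w\,d\nu+O(\|\nu\|),\qquad
\int_M\xi\wedge\Omega_\nu=\int w\,d\nu+O(\|\nu\|).
\]
The first formula holds for all $F$-invariant measures $\nu$, and the second for those on $\Sigma'$.

Let $N=\lceil\sqrt n\,\rceil$. Apply Proposition \ref{p:main} with $t_0=t_1=1$ to the measures $N\mu+\delta_b$ and $N\mu+\mu'$, in both orders. It shows that $\int w\,d\mu$ is within $O(N+\|w\|_\infty/N)=O(\sqrt n)$ of the convex hull of the averages of $w$ over periodic orbits. This proves \eqref{e:link}.

Finally, take $(x_k,y_k)\in\mathbb O$ and $n_k\to\infty$. Let $\Pi$ be a limit point of the measures
\[
\frac1{n_k^2}\sum_{i,j<n_k}\delta_{(f^i(x_k),f^j(y_k))}
\]
on the blow-up of $\D\times\D$ along the diagonal. It is invariant under $f\times f$, and it projects to a product $\mu\times\mu'$ of invariant probability measures. For every $n$, by \eqref{e:link},
\[
n\int W_{\tilde f}\,d\Pi=\int W_{\tilde f^n}\,d\Pi=m_n+\int w\,d\mu+O(1)=n\rho+o(n).
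\]
Hence $\int W_{\tilde f}\,d\Pi=\rho$. As $W_{\tilde f}$ is continuous on the blow-up and the sequences were arbitrary, the convergence is uniform.
\end{proof}

\end{document}
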